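\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Rea}{\operatorname{Re}}
\title[Generic periodic potentials and heat invariants]{A generic periodic potential is determined by its heat invariants in every dimension $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\T$ be any flat torus of dimension $d\ge2$. We show that a generic
$V\in C^\infty(\T;\R)$ is determined, up to an isometry of $\T$, by the heat
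invariants of $-\Delta+V$. In particular, it is determined by its integrated
density of states, and also by its spectrum at any single quasimomentum.
The proof adds a small, rapidly oscillating term to $V$. A positivity property
of the heat invariants of high order then gives inequalities between the
Fourier coefficients of $V$ and those of any potential with the same
invariants. Two invariants of low order force these inequalities to be
equalities.
\end{abstract}
\maketitle

\section{Introduction and main results}

This paper concerns the inverse spectral problem for the periodic
Schr\"odinger operator $-\Delta+V$. Let $\Gamma\subset\R^d$ be a lattice, and
let
\[
 \Gamma^*=\{p\in\R^d:p\cdot\gamma\in2\pi\Z\text{ for all }\gamma\in\Gamma\}.
\]
Put $\T=\R^d/\Gamma$ and $\X=C^\infty(\T;\R)$. The finite group of orthogonal
maps preserving $\Gamma$ is denoted by $O(\Gamma)$. Two potentials $V,W\in\X$
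are \emph{congruent} if
\[
 W(x)=V(Rx+a)\quad\text{for some }R\in O(\Gamma),\ a\in\R^d.
\]

For $k\in\R^d$, the operator $H_V(k)=(-i\nabla+k)^2+V$ on $L^2(\T)$ has
eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$. These are the \emph{band
functions}. The \emph{integrated density of states} is
\[
 \mathcal N_V(\lambda)=(2\pi)^{-d}\int_{\R^d/\Gamma^*}
 \#\{j:\lambda_j(k)\le\lambda\}\,dk.
\]
As $t\downarrow0$,
\begin{equation}\label{eq:heat}
 \frac{\tr e^{-tH_V(k)}}{\operatorname{vol}\T}
 \sim\int e^{-t\lambda}\,d\mathcal N_V(\lambda)
 \sim(4\pi t)^{-d/2}\sum_{j\ge0}h_j(V)(-t)^j.
\end{equation}
The numbers $h_j(V)$ are the \emph{heat invariants} of $V$. They do not depend
on $k$, and they agree for congruent potentials.

In dimension one, a generic potential lies on an infinite-dimensional torus of
potentials with the same band functions \cite{MT}. In higher dimensions one
expects rigidity. Eskin, Ralston, and Trubowitz \cite{ERT} considered lattices
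in which $|\gamma|=|\gamma'|$ implies $\gamma=\pm\gamma'$. They proved that the
spectrum of $H_V(0)$ then determines all band functions of a real analytic
potential, and they obtained rigidity for certain classes of analytic
potentials. Further rigidity results on tori are in
\cite{GK,Guillemin,Veliev,Waters}. For the discrete operator on $\Z^2$,
Gieseker, Kn\"orrer, and Trubowitz \cite{GKT} showed that the density of states
of a generic potential determines its Bloch variety. See
\cite{BFL,CFK,LiuFermi} for recent work on discrete isospectrality, and
\cite{Kuchment} for background.

Liu \cite{Liu} recently proved that the Bloch variety of $-\Delta+V$ is
irreducible modulo periodicity in every dimension. Thus a small piece of one
band determines all the bands. We ask how much spectral information is needed
to determine the potential itself. For a generic potential, the expansion
\eqref{eq:heat} is already enough.

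\begin{theorem}\label{thm:main}
For every $d\ge2$ and every lattice $\Gamma\subset\R^d$, there is a dense
$G_\delta$ set $\mathcal G\subset\X$ with the following property. If
$V\in\mathcal G$, $W\in\X$, and $h_j(W)=h_j(V)$ for all $j$, then $W$ is
congruent to $V$.
\end{theorem}

\begin{theorem}\label{thm:data}
Let $V\in\mathcal G$ and $W\in\X$. Each of the following implies that $W$ is
congruent to $V$.
\begin{enumerate}
\item $\mathcal N_W=\mathcal N_V$.
\item For one pair $k,k'\in\R^d$, the operators $H_V(k)$ and $H_W(k')$ have the
same eigenvalues, with multiplicity.
\item $\Gamma=(2\pi\Z)^d$, and some band function of $W$ agrees with some band
function of $V$ on a nonempty open subset of $\R^d$.
\end{enumerate}
\end{theorem}

Part (1) is a continuum counterpart of the theorem of \cite{GKT}, and it
recovers the potential as well as the Bloch variety. Part (2) with $k=k'=0$
says that one can hear a generic potential on every flat torus, including the
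cubic torus, where the method of \cite{ERT} does not apply. We know of no
earlier result of either kind for generic smooth potentials. The potential $W$
is arbitrary in $\X$. Some condition on $V$ is necessary, because separable
potentials $\sum_jv_j(x_j)$ inherit the isospectral deformations of dimension
one.

\subsection{Idea of the proof}
By Baire's theorem, it is enough to approximate a trigonometric polynomial $V$
by potentials that are \emph{nearly} determined by their heat invariants. We
add to $V$ a small \emph{probe} $U$, whose frequencies are close to
$\pm N\omega_0$. Here $N$ is large and $\omega_0$ is a generic unit vector.

The heat invariants of high order of $V+U$ are dominated by their part
quadratic in $U$. A linear combination of them, with coefficients given by a
polynomial $f$, takes the form
\begin{equation}\label{eq:idea}
 \langle U,f(-\Delta+4V)U\rangle+\text{a correction linear in }V
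\end{equation}
up to smaller terms (Lemma~\ref{lem:expansion}). Any potential with the same
invariants has a decomposition $W+U'$ of the same kind. We choose $f$ to be a
square for which the first term of \eqref{eq:idea} is negligible for $V+U$.
For $W+U'$ that term is nonnegative. This gives an inequality between the two
corrections (Theorem~\ref{thm:probe}). The coefficient of $\widehat V(p)$ in
the correction contains the factor $|p|^2-(\omega_0\cdot p)^2$, which vanishes
identically when $d=1$.

The obstacle is that $U'$ may oscillate in directions other than $\omega_0$.
To control these, we first add to $V$ an \emph{anchor} $Y$ at an intermediate
frequency. It is chosen so that one of the inequalities is an almost extremal
case of the Cauchy--Schwarz inequality. This forces $U'$ to oscillate almost
entirely in the directions $\pm R\omega_0$, for a single isometry $R$
(Lemma~\ref{lem:anchor}). After composing $W$ with $R$, the remaining
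inequalities lead to
\[
 |\widehat W(p)|\ge|\widehat V(p)|,\qquad
 \Rea\prod_{i=1}^3\widehat W(p_i)\ge\Rea\prod_{i=1}^3\widehat V(p_i)
 \quad(p_1+p_2+p_3=0).
\]
The invariants $h_2$ and $h_3$ show that equality holds throughout, and this
determines $V$.

Three ingredients are borrowed. Sobolev bounds from heat invariants are a
standard tool for isospectral sets; see \cite{Bruning}. Our limit measures are
a discrete variant of the two-microlocal measures used in \cite{AM}. The last
step is a version of the recovery of a function from its triple correlation
\cite{AK}.

\section{Basics of heat invariants and lattices}\label{sec:basics}
\subsection{Heat invariants}
Integrals over $\T$ use normalized Lebesgue measure. We put
$\widehat V(p)=\int_\T Ve^{-ip\cdot x}\,dx$ for $p\in\Gamma^*$, and
$\widehat V(p)=0$ for $p\notin\Gamma^*$. Let
\[
 \|V\|_j^2=\sum_p|p|^{2j}|\widehat V(p)|^2,\qquad
 |V|_j=\sum_p(1+|p|)^j|\widehat V(p)|.
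\]
Then $|V|_j\le C\|V\|_{H^{j+d}}$.

Let $g_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$. By the Feynman--Kac formula
\cite{Simon}, the heat kernel of $-\Delta+V$ on $\R^d$ is
\[
 \mathcal K_t(x,y)=g_t(x-y)\,\mathbb E\exp\Bigl(-t\int_0^1
 V\bigl(ux+(1-u)y+\sqrt{2t}\,B_u\bigr)\,du\Bigr),
\]
where $B$ is a Brownian bridge. Taylor's formula gives
\begin{equation}\label{eq:hadamard}
 \mathcal K_t(x,y)/g_t(x-y)\sim\sum_{k\ge0}(-t)^ka_k(x,y),
\end{equation}
uniformly in $x,y$, and $h_k(V)=\int_\T a_k(x,x)\,dx$. Here $a_0=1$, and
\begin{equation}\label{eq:a12}
\begin{gathered}
 a_1=\int_0^1V(ux+(1-u)y)\,du,\qquad a_2=\tfrac12a_1^2-\beta,\\
 \beta=\int_0^1u(1-u)(\Delta V)(ux+(1-u)y)\,du.
\end{gathered}
\end{equation}
In general, $a_k$ is a finite sum of terms
\begin{equation}\label{eq:terms}
 \int_{[0,1]^l}\pi(u)\prod_{i=1}^l(\partial^{\alpha_i}V)(u_ix+(1-u_i)y)\,du,
 \qquad 2l+\sum_i|\alpha_i|=2k,
\end{equation}
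with bounded weights $\pi$ independent of $V$. We use the normalization
\[
 I_j(V)=\frac{2(2j+1)!}{j!}\,h_{j+2}(V),\qquad j\ge0.
\]
For example,
\begin{equation}\label{eq:low}
 h_1(V)=\widehat V(0),\qquad I_0(V)=\|V\|_0^2,\qquad
 I_1(V)=\|V\|_1^2+2\int_\T V^3.
\end{equation}

For a smooth function $b(x,y)$, a polynomial $f$, and $U\in\X$, define
\[
 [b,f]=\int_\T U(x)\,f(-\Delta_y)\bigl(b(x,y)U(y)\bigr)\big|_{y=x}\,dx.
\]

\begin{lemma}\label{lem:second}
The part of $I_j(V+U)$ that is quadratic in $U$ equals
\begin{equation}\label{eq:second}
 \sum_{k+l\le j}c_{kl}(j)\,[a_ka_l,\lambda^{j-k-l}].
\end{equation}
For $j\ge k+l$, the coefficient $c_{kl}(j)=c_{lk}(j)$ is a polynomial in $j$ of
degree $k+l$. In particular,
\[
 c_{00}=1,\quad c_{10}=2j+1,\quad c_{20}=2j(2j+1),\quad c_{11}=2(j-1)(2j+1).
\]
If $\cL=-\Delta+4V$ and $\tilde a_k$ are the coefficients \eqref{eq:hadamard}
of $4V$, then
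\begin{equation}\label{eq:L}
 \langle U,\cL^jU\rangle=\sum_{k\le j}\frac{j!}{(j-k)!}\,[\tilde a_k,\lambda^{j-k}].
\end{equation}
\end{lemma}
\begin{proof}
The expansion \eqref{eq:hadamard} for $V+\varepsilon U$ is uniform in complex
$|\varepsilon|\le1$, so we may compare coefficients of $\varepsilon^2$. By
Duhamel's formula, this coefficient in $\int_\T\mathcal K_t(x,x)\,dx$ is
\[
 \frac{t^2}2\int_0^1\!\int_\T\int_{\R^d}U(x)U(y)\,
 \mathcal K_{ut}(x,y)\,\mathcal K_{(1-u)t}(x,y)\,dy\,dx\,du.
\]
Insert \eqref{eq:hadamard}, and use
\[
 g_{ut}\,g_{(1-u)t}=(4\pi t)^{-d/2}g_{u(1-u)t},\qquad
 g_\tau*\varphi\sim\sum_{i\ge0}\frac{(-\tau)^i}{i!}(-\Delta)^i\varphi.
\]
The integral in $u$ is a beta integral, and we obtain \eqref{eq:second} with
\[
 c_{kl}(j)=\frac{(2j+1)!}{(2j+1-k-l)!}\cdot\frac{(j-l)!}{j!}\cdot
 \frac{(j-k)!}{(j-k-l)!}.
\]
Suppose that $k\ge l$. The first quotient contains the factors
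$2j,2j-2,\dots,2j-2(l-1)$, which cancel the denominator of the second. Hence
$c_{kl}$ is a polynomial of degree $k+l$. Expanding
$\langle U,e^{-t\cL}U\rangle$ in the same way gives \eqref{eq:L}.
\end{proof}

By \eqref{eq:terms} and the case $V=0$ of Lemma~\ref{lem:second},
$I_j(V)-\|V\|_j^2$ is a linear combination of integrals
\begin{equation}\label{eq:monomials}
 \int_\T\prod_{i=1}^l\partial^{\alpha_i}V,\qquad
 3\le l\le j+2,\quad\sum_i|\alpha_i|=2(j+2-l).
\end{equation}
After integration by parts, we may assume that $|\alpha_i|\le j+2-l$ for every
$i$. In particular, $I_j$ is continuous on $C^j$.

\begin{lemma}\label{lem:sobolev}
Let $V,W\in C^j(\T;\R)$ be bounded by $M$, and suppose that $I_i(W)=I_i(V)$ for
$0\le i\le j$, where $j\ge1$. Then, with $C=C(M,j)$,
\[
 \|W\|_{H^j}\le C\|V\|_{H^j},\qquad
 \|W\|_j^2\le\|V\|_j^2+C\|V\|_{H^{j-1}}^2.
\]
\end{lemma}
\begin{proof}
The Gagliardo--Nirenberg inequality \cite[Section 13.3]{Taylor} gives
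\[
 \|\partial^\alpha V\|_{L^{2s/|\alpha|}}\le
 C\|V\|_\infty^{1-|\alpha|/s}\|V\|_{H^s}^{|\alpha|/s}\qquad(|\alpha|\le s).
\]
By H\"older's inequality, \eqref{eq:monomials} is at most
$CM^{l-2}\|V\|_{H^{j+2-l}}^2$. Thus
$\bigl|I_j(V)-\|V\|_j^2\bigr|\le C\|V\|_{H^{j-1}}^2$, and the same holds for
$W$. Both claims follow by induction, starting from $\|W\|_0=\|V\|_0$.
\end{proof}

\subsection{A generic direction}
A linear map of $\R^d$ is \emph{rational} if it maps $\Q\Gamma^*$ into itself.
The \emph{index} of a rational orthogonal map $R$ is the index of
$\Gamma^*\cap R^{-1}\Gamma^*$ in $\Gamma^*$. The maps of index one form
$O(\Gamma)$. Only finitely many maps have index at most $i_0$, since they send
$i_0!\,\Gamma^*$ isometrically into $\Gamma^*$.

\begin{lemma}\label{lem:direction}
There is a unit vector $\omega_0$ with the following properties.
\begin{enumerate}
\item $0<|\omega_0\cdot p|<|p|$ for every $p\in\Gamma^*\setminus\{0\}$.
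\item Let $\omega$ be a unit vector for which the group
\[
 \Gamma_\omega=\{p\in\Gamma^*:\omega\cdot p\in\omega_0\cdot\Gamma^*\}
\]
has rank $d$. Then $\omega=R\omega_0$ for a unique rational orthogonal map $R$.
For $p,p'\in\Gamma^*$, we have $\omega\cdot p'=\omega_0\cdot p$ if and only if
$p'=Rp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $d\ge2$, almost every $\omega_0$ satisfies (1). Almost every $\omega_0$
also satisfies $|T^{\mathsf t}\omega_0|\ne1$ for each of the countably many
rational maps $T$ that are not orthogonal. Fix such an $\omega_0$. If
$\Gamma_\omega$ has rank $d$, the relation $\omega\cdot p'=\omega_0\cdot Tp'$
on $\Gamma_\omega$ defines a rational map $T$. Then
$\omega=T^{\mathsf t}\omega_0$, so $T$ is orthogonal. Take $R=T^{-1}$. The other
assertions hold because $p\mapsto\omega_0\cdot p$ is injective on $\Q\Gamma^*$.
\end{proof}

We fix $\omega_0$ from now on, and write $s_q=\omega_0\cdot q$.

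\section{High-frequency probes}\label{sec:probe}
Let $P\subset\Gamma^*$ be finite, $w:P\to\C$, and $S=\{s_q:q\in P\}$. On
$\mathbb S^{d-1}\times\R$, define
$\tau_p(\omega,s)=(\omega,s+\omega\cdot p)$. A \emph{$w$-system} is a family
$\mu=(\mu_p)_{p\in\Gamma^*}$ of complex measures on $\mathbb S^{d-1}\times\R$
with two properties.
\begin{itemize}
\item[(S1)] The measure $\mu_0$ is positive and invariant under
$\omega\mapsto-\omega$. Its image under $(\omega,s)\mapsto s$ is
$\sum_{q\in P}|w_q|^2\delta_{s_q}$.
\item[(S2)] For every Borel set $E$ and every finite $Q\subset\Gamma^*$, the
matrix $\bigl(\mu_{q'-q}(\tau_qE)\bigr)_{q,q'\in Q}$ is positive semidefinite.
\end{itemize}
Taking $Q=\{0,p\}$, we obtain
\begin{equation}\label{eq:CS}
 \mu_{-p}(\tau_pE)=\overline{\mu_p(E)},\qquad
 |\mu_p|(E)\le\mu_0(E)^{1/2}\mu_0(\tau_pE)^{1/2}.
\end{equation}

Let $\Phi:S\to\R$ be nondecreasing. With $\sigma=\omega\cdot p$, put
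\[
 \kappa_\Phi(\omega,s,p)=(|p|^2-\sigma^2)\,\frac{\Phi(s+\sigma)-\Phi(s)}{\sigma^3}
\]
if $s,s+\sigma\in S$ and $\sigma\ne0$. Otherwise put $\kappa_\Phi=0$. Define the
real numbers
\begin{align*}
 \J_\Phi(W,\mu)&=\sum_p\widehat W(p)\int\kappa_\Phi(\omega,s,p)\,d\mu_p(\omega,s),\\
 \J_\Phi(V,w)&=\sum_{q,q'\in P}\widehat V(q'-q)\,
 \kappa_\Phi(\omega_0,s_q,q'-q)\,w_q\overline{w_{q'}}.
\end{align*}
This section is devoted to the following statement.

\begin{theorem}\label{thm:probe}
Let $V$ be a real trigonometric polynomial, $\mathcal F$ a finite family of
nondecreasing functions on $S$, $M,\delta>0$, and $\ell\ge d+2$ an integer.
There is a sequence $V_\nu\in\X$ converging to $V$ in $C^\ell$ with the
following property.

Suppose that, for infinitely many $\nu$, a potential $W_\nu\in\X$ with
$\|W_\nu\|_\infty\le M$ has the same heat invariants as $V_\nu$. Then a
subsequence of $W_\nu$ converges in $C^\ell$ to some $W$, and there is a
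$w$-system $\mu$ such that
\begin{equation}\label{eq:probe}
 \J_\Phi(W,\mu)\ge\J_\Phi(V,w)-\delta\qquad(\Phi\in\mathcal F).
\end{equation}
\end{theorem}

\subsection{Expansion of the invariants of high order}
Fix an even integer $D\ge4$ and an integer $K\ge4D+d+10$. Put $J=2K+D+4$. Let
$N\to\infty$, and let $W\in\X$ depend on $N$ in such a way that
\begin{equation}\label{eq:apriori}
 \|W\|_{H^j}\le C_j(1+N^{j-K})\qquad(j\ge0).
\end{equation}
In particular, $|W|_{K-d}$ is bounded. All constants below are independent
of $N$.

Write $W=W_\flat+U$, where $W_\flat$ contains the frequencies $|p|\le N^{1/2}$
and $U$ contains the others. Let $\cL=-\Delta+4W_\flat$. For $m\in\Gamma^*$, put
\[
 s(\lambda)=\frac{\lambda-N^2}{2N},\qquad t_m=s(|m|^2),\qquad
 x_m=N^K\Bigl(\frac{|m|}N\Bigr)^J\widehat U(m),
\]
and let $\|x\|_{(e)}^2=\sum_m(1+|t_m|)^e|x_m|^2$. For a real polynomial $F$ of
degree at most $D$, define
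\[
 f(\lambda)=\Bigl(\frac\lambda{N^2}\Bigr)^JF(s(\lambda))=\sum_{j=J}^{J+D}f_j\lambda^j,
 \qquad I(f;W)=\sum_jf_jI_j(W).
\]
Note that $|f_j|\le CN^{D-2j}$. Finally, with $\sigma=\omega\cdot p$, let
\begin{equation}\label{eq:kF}
 k_F(\omega,s,p)=2\int_0^1F(s+u\sigma)\,du+|p|^2\int_0^1u(1-u)F''(s+u\sigma)\,du.
\end{equation}

\begin{lemma}\label{lem:expansion}
We have
\begin{equation}\label{eq:first}
 N^{2K}I(f;W)=\sum_mF(t_m)|x_m|^2+O(N^{-1})\bigl(1+\|x\|_{(D)}^2\bigr).
\end{equation}
If $\deg F\le D-4$ and $\|x\|_{(D)}$ is bounded, then
\begin{equation}\label{eq:refined}
 N^{2K+2}\bigl(I(f;W)-\langle U,f(\cL)U\rangle\bigr)
 =\sum_{p,m}\widehat W(p)\,k_F\Bigl(\frac m{|m|},t_m,p\Bigr)x_m\overline{x_{m+p}}+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Call a term \emph{negligible} if it is $O(N^{-2K-3})$.

\emph{Step 1: terms not quadratic in $U$.}
Write $\|W\|_j^2$ and the integrals \eqref{eq:monomials} as sums over
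frequencies adding up to zero, and substitute $W=W_\flat+U$. If at most one
factor is $U$, then all frequencies are $O(N^{1/2})$. Such terms contribute
$O(|f_j|N^j)=O(N^{D-J})$, which is negligible.

Suppose that at least three factors are $U$. The two largest frequencies are
comparable, and the three largest belong to $U$. So these terms contribute at
most $C|f_j|\,\|U\|_{H^j}^2|U|_0$. This is negligible by \eqref{eq:apriori},
because $|U|_0\le CN^{-(K-d)/2}\le CN^{-D-3}$.

\emph{Step 2: quadratic terms of high order.}
The remaining part of $I(f;W)$, and also $\langle U,f(\cL)U\rangle$, are given
by Lemma~\ref{lem:second} with $V=W_\flat$. Let $b$ be one of the functions
$a_ka_l$ with $k+l=r$, or $\tilde a_r$. We call $r$ its \emph{order}. By
\eqref{eq:terms},
\[
 b(x,y)=\int e^{i(\zeta\cdot x+\zeta'\cdot y)}\,d\nu_b(\zeta,\zeta'),
\]
where $p=\zeta+\zeta'\in\Gamma^*$ and $|\zeta|,|\zeta'|\le rN^{1/2}$ on the
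support of $\nu_b$. Hence, for every polynomial $\phi$,
\begin{equation}\label{eq:fourier}
 [b,\phi]=\int\sum_m\phi(|m+\zeta'|^2)\,\widehat U(m)\,
 \overline{\widehat U(m+p)}\,d\nu_b.
\end{equation}
In every nonzero summand, $|m|$ and $|m+p|$ exceed $N^{1/2}$. Therefore they
are comparable, and $|m+\zeta'|\le C|m|$.

At most $2r$ derivatives of $W_\flat$ occur in $b$, so the total variation of
$\nu_b$ is $O(N^r)$. Thus
\[
 \bigl|f_j\,[b,\lambda^{j-r}]\bigr|\le CN^{D-2j+r}\|U\|_{H^{j-r}}^2
 \le CN^{D-j}+CN^{D-r-2K}.
\]
All terms of order $r\ge D+3$ are therefore negligible.

\emph{Step 3: quadratic terms of low order.}
Let $r\le D+2$. Since $|W|_{4D+4}$ is bounded,
\begin{equation}\label{eq:moments}
 \int(1+|\zeta|+|\zeta'|)^{2D}\,d|\nu_b|\le C.
\end{equation}
Summation over $j$ produces the expression
$[b,\lambda^{-r}c(\lambda\partial_\lambda)f]$, where $c$ is a polynomial of
degree at most $r$. The function $\lambda^{-r}c(\lambda\partial_\lambda)f$ is a
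fixed linear combination of
\[
 \phi_i(\lambda)=N^{-i}\lambda^{i-r}\Bigl(\frac\lambda{N^2}\Bigr)^J
 F^{(i)}(s(\lambda)),\qquad0\le i\le\deg c.
\]
The definition of $s(\lambda)$ gives
\[
 1+\bigl|s(|m+\zeta'|^2)\bigr|\le
 C(1+|\zeta|+|\zeta'|)^2\min(1+|t_m|,\,1+|t_{m+p}|).
\]
For $|m|>N^{1/2}$, we also have the two bounds
\[
 |m|^{-2}\le N^{-1},\qquad |m|^{-2}\le CN^{-2}(1+|t_m|).
\]
Insert these into \eqref{eq:fourier}, and use \eqref{eq:moments} and the
Cauchy--Schwarz inequality. The two bounds give, respectively,
\begin{align}
 N^{2K}\bigl|[b,\phi_i]\bigr|&\le CN^{-r}\|x\|_{(D)}^2,\label{eq:crude}\\
 N^{2K}\bigl|[b,\phi_i]\bigr|&\le CN^{i-2r}\|x\|_{(D-2)}^2
 \qquad(r\le2,\ \deg F\le D-4).\label{eq:fine}
\end{align}
The term of order zero is $N^{-2K}\sum_mF(t_m)|x_m|^2$. So \eqref{eq:crude}
proves \eqref{eq:first}.

\emph{Step 4: the difference.}
Assume now the hypotheses of \eqref{eq:refined}. Terms of order $r\ge3$ are
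negligible by \eqref{eq:crude}, and the terms of order zero cancel. By
\eqref{eq:a12}, $\tilde a_1=4a_1$ and $\tilde a_2=8a_1^2-4\beta$. In order one,
the difference between \eqref{eq:second} and \eqref{eq:L} has coefficient
\[
 2(2j+1)a_1-4ja_1=2a_1.
\]
In order two, its coefficient is
\[
 2c_{20}(j)a_2+c_{11}(j)a_1^2-j(j-1)\tilde a_2=-4j(j-1)\beta+\cdots,
\]
where the omitted terms have degree at most one in $j$. They are negligible by
\eqref{eq:fine}. Hence
\[
 I(f;W)-\langle U,f(\cL)U\rangle=2[a_1,f/\lambda]-4[\beta,f'']+O(N^{-2K-3}).
\]

Evaluate the two brackets by \eqref{eq:a12} and \eqref{eq:fourier}. Here
$\zeta'=up$ with $0\le u\le1$, and $\Delta$ contributes the factor $-|p|^2$.
Fix $p$, keep $t_m$ bounded, and put $\lambda=|m+up|^2$ and
$\sigma=p\cdot m/|m|$. Then $|m|/N\to1$ and
\[
 N^2f(\lambda)/\lambda=F(t_m+u\sigma)+o(1),\qquad
 4N^2f''(\lambda)=F''(t_m+u\sigma)+o(1).
\]
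This gives the summands in \eqref{eq:refined}. The contributions of large
$|t_m|$ are uniformly small, because \eqref{eq:fine} uses the exponent $D-2$
while $\|x\|_{(D)}$ is bounded. Those of large $|p|$ are uniformly small,
because $|W|_{2D+3}$ is bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:probe}}
\begin{proof}
\emph{Step 1: choice of the probe.}
Let $G_1$ be a nonzero real polynomial whose zero set is
\[
 S'=\{s_{q+p}:q\in P,\ \ p=0\text{ or }\widehat V(p)\ne0\}\supset S.
\]
For $\Phi\in\mathcal F$, choose a continuous function $\varphi$ that vanishes
near $S'$ and satisfies $\int_s^{s'}\varphi^2=\Phi(s')-\Phi(s)$ for
$s,s'\in S$. Approximate $\varphi/G_1^2$ on the convex hull of $S$ by a real
polynomial $G_2$, and put $F=(G_1^2G_2)^2$. A primitive of $F$ then
approximates $\Phi$ on $S$ as well as we wish.

Any limit $W$ as in the theorem has $|W|_2\le C(V,M)$, by
Lemma~\ref{lem:sobolev}. Also, $|\mu_p|$ has mass at most $\sum_q|w_q|^2$. We
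may therefore fix the approximations in advance, so that it suffices to prove
\eqref{eq:probe} with $\delta=0$ when $\Phi$ is a primitive of one of these
finitely many polynomials $F$.

Choose an even $D$ with $D\ge2\#S+4$ and $D\ge\deg F+4$ for all these $F$. Let
$K=\ell+4D+d+10$. Take $\xi_\nu\in\Gamma^*$ with
$\xi_\nu=\nu\omega_0+O(1)$, put $N=|\xi_\nu|$, and define
\[
 V_\nu=V+U_\nu,\qquad
 U_\nu(x)=2N^{-K}\Rea\sum_{q\in P}w_qe^{i(\xi_\nu+q)\cdot x}.
\]
Then $V_\nu\to V$ in $C^\ell$, and $V_\nu$ satisfies \eqref{eq:apriori}. By
Lemma~\ref{lem:sobolev}, so does $W_\nu$. Since $H^K$ embeds compactly in
$C^\ell$, we may assume that $W_\nu\to W$ in $C^\ell$.

\emph{Step 2: the $w$-system.}
For $V_\nu$, the sequence $x$ is supported on the points $\pm(\xi_\nu+q)$, with
\begin{equation}\label{eq:Vdata}
 x_{\xi_\nu+q}\to w_q,\qquad t_{\xi_\nu+q}=s_q+O(N^{-1}).
\end{equation}
From now on, $x$ denotes the sequence associated with $W_\nu$. We have
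$I(f;W_\nu)=I(f;V_\nu)$ for every $f$. Apply \eqref{eq:first} to both
potentials with the polynomial $(1+s^2)^{D/2}$. This gives
\[
 \|x\|_{(D)}^2\le C+CN^{-1}\|x\|_{(D)}^2.
\]
The left side is finite because $W_\nu$ is smooth, so it is bounded.

After passing to a subsequence, the limits
\[
 \mu_p=\lim\frac12\sum_mx_m\overline{x_{m+p}}\,\delta_{(m/|m|,\,t_m)}
\]
exist for all $p$. The convergence holds against continuous functions that are
$O((1+|s|)^{D-1})$. By \eqref{eq:first} and \eqref{eq:Vdata}, the image of
$\mu_0$ on $\R$ has the same moments of order at most $2\#S$ as
$\sum_q|w_q|^2\delta_{s_q}$. Testing with $\prod_{s'\in S}(s-s')^2$ shows that
it is supported on $S$. Lagrange interpolation then identifies its masses.
Since $|x_{-m}|=|x_m|$, property (S1) follows.

For bounded $t_m$, the point associated with $m+q$ differs by $o(1)$ from
$\tau_q(m/|m|,t_m)$. So (S2) is the limit of the inequalities
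\[
 \sum_m\psi\Bigl(\frac m{|m|},t_m\Bigr)\Bigl|\sum_{q\in Q}z_qx_{m+q}\Bigr|^2\ge0,
\]
where $z\in\C^Q$ and $\psi\ge0$ is continuous with compact support.

\emph{Step 3: positivity.}
Let $F=(G_1^2G_2)^2$. Since $J$ is even, $f$ is the square of a real
polynomial. Thus the term $\langle U,f(\cL)U\rangle$ associated with $W_\nu$ is
nonnegative.

For $V_\nu$ and large $\nu$, we have $U=U_\nu$ and $\cL=-\Delta+4V$. On Fourier
modes $\pm(\xi_\nu+q)$ with $q$ in a fixed finite set, the operator
$s(\cL)$ equals $\operatorname{diag}(s_q)+O(N^{-1})$. The error couples $q$
only to itself and to those $q+p$ with $\widehat V(p)\ne0$. Consequently,
$G_1(s(\cL))N^KU_\nu$ is $O(N^{-1})$. Up to $O(N^{-2})$, it is supported on modes
with $s_q\in S'$. A second application of $G_1(s(\cL))$ gives
$G_1(s(\cL))^2N^KU_\nu=O(N^{-2})$. Therefore
\[
 N^{2K+2}\langle U_\nu,f(\cL)U_\nu\rangle=O(N^{-2}).
\]
Applying \eqref{eq:refined} to both potentials, we obtain
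\begin{equation}\label{eq:limit}
 \sum_p\widehat W(p)\int k_F(\omega,s,p)\,d\mu_p
 \le\sum_{q,q'\in P}\widehat V(q'-q)\,k_F(\omega_0,s_q,q'-q)\,w_q\overline{w_{q'}}.
\end{equation}

By \eqref{eq:CS}, $\mu_p$ is carried by the points with $s,s+\sigma\in S$. At
these two values, $F$ and $F''$ vanish. If $\sigma=0$, then $k_F=0$. Otherwise,
two integrations by parts give
\[
 \int_0^1u(1-u)F''(s+u\sigma)\,du=-\frac2{\sigma^2}\int_0^1F(s+u\sigma)\,du.
\]
In both cases $k_F=-2\kappa_\Phi$, where $\Phi'=F$. Thus \eqref{eq:limit} is the
required inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Put $c(0)=0$ and $c(p)=(|p|^2-s_p^2)/s_p^2$ for $p\in\Gamma^*\setminus\{0\}$.
By Lemma~\ref{lem:direction}, $c(p)>0$ for $p\ne0$. Let $Q\subset\Gamma^*$ be
finite and nonempty, and let $R$ be a rational orthogonal map. Denote by
$\Lambda(Q;W,R)$ the largest eigenvalue of the Hermitian matrix
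\begin{equation}\label{eq:matrix}
 \Bigl(c(q'-q)\,\widehat W\bigl(R(q'-q)\bigr)\Bigr)_{q,q'\in Q}.
\end{equation}
It is nonnegative, since the matrix has trace zero. It is unchanged if we
translate $Q$ or replace $R$ by $-R$. We write
$\Lambda(Q;W)=\Lambda(Q;W,\mathrm{Id})$.

\begin{lemma}\label{lem:anchor}
Let $V$ be a real trigonometric polynomial, and let
$Q_1,\dots,Q_b\subset\Gamma^*$ be finite nonempty sets. Let $M,\varepsilon>0$,
let $k\ge3$ be an integer, and put $\ell=k+d+1$. For every sufficiently large
$\rho$, there are a real trigonometric polynomial $Y=Y_\rho$ and data
$P,w,\mathcal F,\delta$ as in Section~\ref{sec:probe} such that the following
statements hold.
\begin{enumerate}
\item $Y_\rho\to0$ in $C^k$, and its frequencies have length $(1+o(1))\rho$.
\item Let $W\in C^\ell(\T;\R)$ satisfy $\|W\|_\infty\le M$ and
$I_j(W)=I_j(V+Y)$ for $j\le\ell$. Suppose that some $w$-system $\mu$ satisfies
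\begin{equation}\label{eq:hyp}
 \J_\Phi(W,\mu)\ge\J_\Phi(V+Y,w)-\delta\qquad(\Phi\in\mathcal F).
\end{equation}
Then there is a rational orthogonal map $R$ such that
\[
 \Lambda(Q_a;W,R)\ge\Lambda(Q_a;V)-\varepsilon\qquad(1\le a\le b).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: construction of $w$.}
Choose $\gamma\in(0,1]$ such that $|s_q-s_{q'}|\ge\gamma$ whenever $q\ne q'$
lie in the same $Q_a$. Let $N_0\ge1$ be a large number, to be fixed in Step 4.
Translate the sets $Q_a$ so that the convex hulls of the sets
$\omega_0\cdot Q_a$ are at distance at least $N_0$ from one another. Let $Q$ be
their union. Choose $L\ge\diam Q+N_0$, and choose an integer $m$ such that all
nonzero vectors of $m\Gamma^*$ are longer than $L$.

Fix exponents $(d-1)/d<\theta<\theta'<1$. Fix also a unit vector $v$ with
$0<\omega_0\cdot v<1$ that is not fixed by any rational orthogonal map other
than the identity. By the pigeonhole principle, there are $\sigma_0\in\R$ and a
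set $A_0\subset m\Gamma^*\cap\{|t|\le\rho^\theta\}$ such that
\begin{equation}\label{eq:A0}
 n:=\#A_0\ge c_0\rho^{\theta d},\qquad
 s_t\in\sigma_0+[0,\gamma/4]+L\Z\quad(t\in A_0),
\end{equation}
with $c_0>0$ independent of $\rho$. Put
\[
 A=Q+A_0,\qquad B=m\Gamma^*\cap\{|t-\rho v|\le\rho^{\theta'}\},\qquad P=A\cup B.
\]
The sets $S_A=\omega_0\cdot A$ and $S_B=\omega_0\cdot B$ are at distance
comparable to $\rho$, and $S_B$ lies to the right of $S_A$.

Choose $z:Q\to\C$ such that, for every $a$,
\[
 \sum_{q\in Q_a}|z_q|^2=\frac1b,\qquad
 \sum_{q,q'\in Q_a}c(q'-q)\widehat V(q'-q)z_q\overline{z_{q'}}=\frac1b\Lambda(Q_a;V).
\]
Define $w_{q+t}=z_q/\sqrt n$ for $q\in Q$ and $t\in A_0$, and put
$w=(\#B)^{-1/2}$ on $B$. Then $|w|^2$ has total mass one on each of $A$ and $B$.

\emph{Step 2: construction of $Y$.}
For $p\in B-A$, let
\[
 y(p)=\sum_{q\in A,\ q+p\in B}w_q\overline{w_{q+p}}.
\]
The points of $Q$ are distinct modulo $m\Gamma^*$. Hence
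$y(t-q)=z_q\sqrt{n/\#B}$ whenever $q\in Q$, $t\in m\Gamma^*$, and
$|t-\rho v|\le\rho^{\theta'}-\rho^\theta$. It follows that
$\|y\|_{\ell^2}^2\ge(1-o(1))n$.

Let $Y$ be the real trigonometric polynomial with frequencies in $\pm(B-A)$
such that $\widehat Y$ is a positive multiple of $\overline y$ on $B-A$, and
$\|Y\|_\ell=\rho^{1/2}$. Then $\|Y\|_{H^{\ell-1}}=O(\rho^{-1/2})$, which gives
(1). By Lemma~\ref{lem:sobolev}, every $W$ as in (2) satisfies
\begin{equation}\label{eq:Wbounds}
 |W|_3\le C(V,M,\ell),\qquad\|W\|_\ell\le(1+o(1))\rho^{1/2}.
\end{equation}

Let $\Phi_0$ be the indicator function of $S_B$, and set
\[
 \kappa_0=\frac{1-(\omega_0\cdot v)^2}{(\omega_0\cdot v)^3},\qquad
 \delta=\sqrt2\,\kappa_0\,\rho^{-\ell-1/2}.
\]
For $q\in A$ and $q+p\in B$, we have $|p|=(1+o(1))\rho$ and
$\kappa_{\Phi_0}(\omega_0,s_q,p)=(1+o(1))\kappa_0/\rho$. Therefore
\begin{equation}\label{eq:lower}
 \J_{\Phi_0}(V+Y,w)=(1+o(1))\,\delta\,\|y\|_{\ell^2}\ge(1-o(1))\,\delta\sqrt n.
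\end{equation}

\emph{Step 3: $\mu$ concentrates on one pair of directions.}
For a rational orthogonal map $R$ and $q\in P$, put
$\alpha_R(q)=\mu_0(\{(R\omega_0,s_q)\})$. Write $\alpha_R(A)$ and $\alpha_R(B)$
for the sums of $\alpha_R$ over $A$ and $B$. By (S1),
\[
 \alpha_{-R}=\alpha_R,\qquad\sum_R\alpha_R(A)\le1,\qquad\sum_R\alpha_R(B)\le1.
\]
We claim that, for every $\eta>0$ and all large $\rho$, there is an $R$ with
\begin{equation}\label{eq:claim}
 \alpha_R(A)+\alpha_{-R}(A)\ge1-\eta.
\end{equation}

By \eqref{eq:CS},
\begin{equation}\label{eq:upper}
 \J_{\Phi_0}(W,\mu)\le2\sum_p|\widehat W(p)|
 \int_{\{s\in S_A,\ s+\omega\cdot p\in S_B\}}\kappa_{\Phi_0}\,d|\mu_p|.
\end{equation}
On the domain of integration, $p\in\Gamma_\omega$, $|p|\ge c\rho$, and
$\kappa_{\Phi_0}\le C|p|^2\rho^{-3}$. We split \eqref{eq:upper} into three
parts according to $\omega$.

First, suppose that $\Gamma_\omega$ has rank less than $d$. It then has
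$O(r^{d-1})$ points in any ball of radius $r\ge1$, uniformly in $\omega$. By
\eqref{eq:Wbounds},
\[
 \rho^{-3}\sum_{p\in\Gamma_\omega,\ |p|\ge c\rho}|p|^2|\widehat W(p)|
 \le C\rho^{-5/2}\Bigl(\sum_{p\in\Gamma_\omega,\ |p|\ge c\rho}|p|^{4-2\ell}\Bigr)^{1/2}
 \le C\delta\rho^{(d-1)/2}.
\]
By \eqref{eq:CS}, the $\omega$-marginal of $|\mu_p|$ is bounded by that of
$\mu_0$. So these directions contribute
$O(\delta\rho^{(d-1)/2})=o(\delta\sqrt n)$.

By Lemma~\ref{lem:direction}, every other direction has the form
$\omega=R\omega_0$. By \eqref{eq:CS}, it contributes at most
\begin{equation}\label{eq:channel}
 (2+o(1))\frac{\kappa_0}\rho\sum_{p\in B-A}|\widehat W(Rp)|\,y_R(p),
\end{equation}
uniformly in $R$. Here
\[
 y_R(p)=\sum_{q\in A,\ q+p\in B}\sqrt{\alpha_R(q)\alpha_R(q+p)}
\]
if $Rp\in\Gamma^*$, and $y_R(p)=0$ otherwise.

Second, suppose that $R$ has index greater than $i_0$. Each coset of
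$\Gamma^*\cap R^{-1}\Gamma^*$ contains at most
\[
 n_1=C\bigl(\rho^{\theta d}/i_0+\rho^{\theta(d-1)}\bigr)
\]
points of $A$. Indeed, these points either lie in a hyperplane, or their
differences span $\R^d$. In the latter case, the subgroup has a fundamental
domain of diameter $O(\rho^\theta)$, and we compare volumes. Apply Young's
inequality on each coset, and then the Cauchy--Schwarz inequality. This gives
$\|y_R\|_{\ell^2}^2\le n_1\alpha_R(A)\alpha_R(B)$. By \eqref{eq:Wbounds} and
\eqref{eq:channel}, all such $R$ together contribute at most
\[
 C\delta\sqrt{n_1}\sum_R\sqrt{\alpha_R(A)\alpha_R(B)}
 \le\bigl(Ci_0^{-1/2}+o(1)\bigr)\delta\sqrt n.
\]

Third, consider the finitely many $R$ of index at most $i_0$. The vectors $Rv$
are distinct, so the sets $R(B-A)$ are disjoint for large $\rho$. The $n$ points
of $q+A_0$, for $q\in Q$, contribute to $y_R$ only on $-q+m\Gamma^*$. These
cosets are disjoint, so Young's inequality gives
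$\|y_R\|_{\ell^2}^2\le n\,\alpha_R(A)\alpha_R(B)$. We sum \eqref{eq:channel}
over $R$ and apply the Cauchy--Schwarz inequality once, on the union of the
sets $R(B-A)$. By \eqref{eq:Wbounds}, the total is at most
\[
 (\sqrt2+o(1))\,\delta\sqrt n\Bigl(\sum_R\alpha_R(A)\alpha_R(B)\Bigr)^{1/2}
 \le(1+o(1))\,\delta\sqrt n\,\bigl(2\max_R\alpha_R(A)\bigr)^{1/2}.
\]

We include $\Phi_0$ in $\mathcal F$. Comparing the three bounds with
\eqref{eq:hyp} and \eqref{eq:lower}, we find
\[
 \bigl(2\max_R\alpha_R(A)\bigr)^{1/2}\ge1-Ci_0^{-1/2}-o(1).
\]
Taking first $i_0$ and then $\rho$ large proves \eqref{eq:claim}.

\emph{Step 4: comparison of the eigenvalues.}
By \eqref{eq:A0}, $S_A$ is covered by the intervals
\[
 T_{q,\nu}=\sigma_0+s_q+\nu L+[0,\gamma/4],\qquad q\in Q,
\]
where $\nu$ runs over the integers that occur in \eqref{eq:A0}. These intervals
are at distance at least $3\gamma/4$ from one another. For $1\le a\le b$, define
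a continuous nondecreasing function $\Phi_a$ as follows. Whenever $q,q'\in Q_a$
are consecutive in the order of $s_q$, it increases linearly by $s_{q'}-s_q$
across the gap between $T_{q,\nu}$ and $T_{q',\nu}$. Elsewhere it is locally
constant. Let $\mathcal F=\{\Phi_0,\dots,\Phi_b\}$.

The function $\Phi_a$ has slope at most $2$. It is constant on $S_B$ and on each
$T_{q,\nu}$. Hence
\begin{equation}\label{eq:kappa}
 0\le\kappa_{\Phi_a}(\omega,s,p)\le4\gamma^{-2}|p|^2,
\end{equation}
and $\kappa_{\Phi_a}=0$ unless $s$ or $s+\omega\cdot p$ belongs to $S_A$.

Call a pair of points of $P$ \emph{principal} if it has the form $(q+t,q'+t)$
with $q,q'\in Q_a$ and $t\in A_0$. For such a pair,
$\kappa_{\Phi_a}(\omega_0,s_{q+t},q'-q)=c(q'-q)$. For any other pair with
$\kappa_{\Phi_a}\ne0$, the two points are at distance at least $N_0$. By
\eqref{eq:kappa} and the choice of $z$,
\begin{equation}\label{eq:Vside}
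 \J_{\Phi_a}(V+Y,w)\ge\frac1b\Lambda(Q_a;V)-\frac C{N_0}.
\end{equation}
In this step, $C$ depends only on $V,M,\ell,\gamma$.

Let $R$ satisfy \eqref{eq:claim}. By \eqref{eq:CS}, \eqref{eq:Wbounds}, and
\eqref{eq:kappa}, the directions $\omega\ne\pm R\omega_0$ contribute
$O(\eta^{1/2})$ to $\J_{\Phi_a}(W,\mu)$. For $\omega=\pm R\omega_0$, the pairs
that are not principal contribute $O(1/N_0)$.

It remains to treat the principal pairs. Fix $t\in A_0$ and $\omega=R\omega_0$.
For $q,q'\in Q_a$, put
\[
 X_{qq'}=\mu_{R(q'-q)}\bigl(\{(R\omega_0,s_{q+t})\}\bigr)
\]
if $R(q'-q)\in\Gamma^*$, and $X_{qq'}=0$ otherwise. The matrix $X$ is block
diagonal with respect to the cosets of $\Gamma^*\cap R^{-1}\Gamma^*$. Each block
is positive semidefinite by (S2). The contribution of these pairs is the
entrywise pairing of $X$ with the matrix \eqref{eq:matrix}. It is therefore at
most $\Lambda(Q_a;W,R)\tr X$. The same holds for $-R$. By (S1), the traces add
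up to at most $1/b$ as $t$ and the sign vary. Thus
\begin{equation}\label{eq:Wside}
 \J_{\Phi_a}(W,\mu)\le\frac1b\Lambda(Q_a;W,R)+\frac C{N_0}+C\eta^{1/2}.
\end{equation}
Choose $N_0$ large, then $\eta$ small, and then $\rho$ large. Now (2) follows
from \eqref{eq:hyp}, \eqref{eq:Vside}, and \eqref{eq:Wside}.
\end{proof}

Let $\mathcal Q$ be a finite family of finite nonempty subsets of $\Gamma^*$.
Denote by $\mathcal G(M,\mathcal Q,\varepsilon)$ the set of $V\in\X$ with the
following property: if $W\in\X$ has the same heat invariants as $V$ and
$\|W\|_\infty\le M$, then some $R\in O(\Gamma)$ satisfies
\begin{equation}\label{eq:G}
 \Lambda(Q;W,R)>\Lambda(Q;V)-\varepsilon\qquad(Q\in\mathcal Q).
\end{equation}

\begin{lemma}\label{lem:dense}
The set $\mathcal G(M,\mathcal Q,\varepsilon)$ is open and dense in $\X$.
\end{lemma}
\begin{proof}
Suppose that $V_\nu\to V$ in $\X$, and that $W_\nu$ shows that $V_\nu$ lies
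outside the set. By Lemma~\ref{lem:sobolev}, a subsequence of $W_\nu$ converges
in $\X$. Its limit has the heat invariants of $V$, is bounded by $M$, and
violates \eqref{eq:G} for every $R\in O(\Gamma)$. So the complement is closed.

To prove density, fix a basis $e_1,\dots,e_d$ of $\Gamma^*$. It suffices to
approximate, in every $C^k$, a real trigonometric polynomial $V$ with
$\widehat V(e_i)\ne0$ for all $i$. We may enlarge $\mathcal Q$ and decrease
$\varepsilon$. So assume that $\{0,e_i\}\in\mathcal Q$ and
$\varepsilon<\Lambda(\{0,e_i\};V)$ for all $i$.

Apply Lemma~\ref{lem:anchor} with $\varepsilon/2$. Take $\rho$ so large that $Y$
is as small as required in $C^k$, and that $\Lambda(Q;V+Y)=\Lambda(Q;V)$ for
$Q\in\mathcal Q$. Theorem~\ref{thm:probe}, applied to $V+Y$ with the data of
that lemma, gives a sequence $V_\nu\to V+Y$ in $C^\ell$. We claim that
$V_\nu\in\mathcal G(M,\mathcal Q,\varepsilon)$ for all large $\nu$.

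Otherwise, choose potentials $W_\nu$ that show the contrary for infinitely many
$\nu$. Theorem~\ref{thm:probe} gives a limit $W$ and a $w$-system satisfying
the hypotheses of Lemma~\ref{lem:anchor}(2). This $W$ violates \eqref{eq:G} for
every $R\in O(\Gamma)$. On the other hand, Lemma~\ref{lem:anchor} gives a
rational orthogonal map $R$ satisfying \eqref{eq:G}. The sets $\{0,e_i\}$ show
that $\widehat W(Re_i)\ne0$, so $Re_i\in\Gamma^*$ for all $i$. Hence
$R\in O(\Gamma)$, which is a contradiction.
\end{proof}

Say that $V\in\X$ has \emph{independent phases} if $\widehat V(p)\ne0$ for all
$p\ne0$, and the numbers $\arg\widehat V(p)$, with one $p$ taken from each pair
$\pm p$, satisfy no nontrivial integer relation modulo $2\pi$. This is a
countable intersection of open dense conditions on $V$.

\begin{lemma}\label{lem:phases}
Let $V$ have independent phases. Suppose that $W\in\X$ satisfies
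$\widehat W(0)=\widehat V(0)$, $|\widehat W|=|\widehat V|$, and
\begin{equation}\label{eq:triple}
 \Rea\prod_{i=1}^3\widehat W(p_i)=\Rea\prod_{i=1}^3\widehat V(p_i)
 \qquad(p_1+p_2+p_3=0).
\end{equation}
Then $W(x)=V(\pm x+a)$ for some $a\in\R^d$ and some choice of sign.
\end{lemma}
\begin{proof}
For distinct $x,y,z\in\Gamma^*$, put
\[
 \Theta_V(x,y,z)=\arg\bigl(\widehat V(y-x)\widehat V(z-y)\widehat V(x-z)\bigr)
 \in\R/2\pi\Z.
\]
By \eqref{eq:triple}, $\Theta_W=\epsilon\,\Theta_V$ on each triple, for a sign
$\epsilon=\epsilon(\{x,y,z\})$. The sign is unique because the phases are
independent. Both $\Theta_V$ and $\Theta_W$ satisfy
\begin{equation}\label{eq:cocycle}
 \Theta(y,z,u)-\Theta(x,z,u)+\Theta(x,y,u)-\Theta(x,y,z)=0.
\end{equation}

Call a finite subset of $\Gamma^*$ \emph{scalene} if its pairwise differences
are distinct up to sign. For a scalene quadruple, \eqref{eq:cocycle} for $W$ is
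an integer relation among six independent phases of $V$. The coefficient of
each edge is, up to sign, the difference of the values of $\epsilon$ on the two
adjacent faces. So $\epsilon$ is the same on all four faces.

Given two scalene triples, choose $u_1,u_2,u_3$ whose union with either triple
is scalene. Replacing one vertex at a time shows that both triples have the sign
of $\{u_1,u_2,u_3\}$. Thus $\epsilon$ is constant on scalene triples. For an
arbitrary triple, choose $u$ so that the other three faces in
\eqref{eq:cocycle} are scalene. It follows that $\epsilon$ is constant.

After replacing $W(x)$ by $W(-x)$ if necessary, $\Theta_W=\Theta_V$. Then
$p\mapsto\widehat W(p)/\widehat V(p)$, extended by $1$ at $p=0$, is a character
of $\Gamma^*$. Hence it equals $e^{ip\cdot a}$ for some $a$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Let $\mathcal G$ consist of the potentials that have independent phases and
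belong to $\mathcal G(M,\mathcal Q,1/n)$ for all positive integers $M,n$ and
all $\mathcal Q$. By Lemma~\ref{lem:dense} and Baire's theorem, $\mathcal G$ is
a dense $G_\delta$ set.

Let $V\in\mathcal G$, and let $W\in\X$ have the same heat invariants. Since
$O(\Gamma)$ is finite, a single $R\in O(\Gamma)$ satisfies
$\Lambda(Q;W,R)\ge\Lambda(Q;V)$ for all $Q$. Replacing $W$ by $W\circ R$, we may
assume that
\begin{equation}\label{eq:domination}
 \Lambda(Q;W)\ge\Lambda(Q;V)\qquad\text{for all finite nonempty }Q\subset\Gamma^*.
\end{equation}

For $Q=\{0,p\}$, this says that $|\widehat W(p)|\ge|\widehat V(p)|$ for all
$p\ne0$. By \eqref{eq:low}, $\widehat W(0)=\widehat V(0)$ and
$\|W\|_0=\|V\|_0$. Hence $|\widehat W|=|\widehat V|$. Now the equality
$I_1(W)=I_1(V)$ gives
\begin{equation}\label{eq:cubes}
 \int_\T W^3=\int_\T V^3.
\end{equation}

Next, let $p_1,p_2,p_3\ne0$ have sum zero, and take $Q=\{0,p_1,p_1+p_2\}$. The
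number $\Lambda(Q;W)$ is the largest root of
\[
 \lambda^3-\Sigma\lambda=2\Rea\prod_{i=1}^3c(p_i)\widehat W(p_i),\qquad
 \Sigma=\sum_{i=1}^3c(p_i)^2|\widehat W(p_i)|^2.
\]
The constant $\Sigma$ is the same for $V$. Since all three roots are real, the
largest one lies in $[\sqrt{\Sigma/3},\infty)$, where the left side is
increasing. Thus \eqref{eq:domination} implies
\[
 \Rea\prod_{i=1}^3\widehat W(p_i)\ge\Rea\prod_{i=1}^3\widehat V(p_i).
\]
If some $p_i=0$, the two sides are equal. Summing over all triples with sum zero
gives $\int W^3\ge\int V^3$. By \eqref{eq:cubes}, every one of the inequalities
is an equality. Lemma~\ref{lem:phases} now shows that $W$ is congruent to $V$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:data}]
Parts (1) and (2) follow from \eqref{eq:heat} and Theorem~\ref{thm:main}.

For (3), let $B_V\subset\C^d\times\C$ be the Bloch variety, that is, the set of
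$(k,\lambda)$ with $\lambda$ an eigenvalue of $H_V(k)$. We use two facts from
\cite[Theorem 1.1 and Lemma 4.1]{Liu}, valid for every continuous potential on
$\R^d/(2\pi\Z)^d$. Any two irreducible components of $B_V$ differ by an integer
translation in $k$. Also, $B_V$ contains a point at which the eigenvalue is
algebraically simple.

Band functions are real analytic on an open dense set. So the common piece of
band extends to a holomorphic graph contained in $B_V\cap B_W$. The two
varieties therefore share an irreducible component, and the first fact gives
$B_V=B_W$. By the two facts together, the multiple eigenvalues of each operator
form an analytic subset containing no component. This subset has dimension less
than $d$. Hence, for almost every real $k$, both $H_V(k)$ and $H_W(k)$ have
simple spectrum, and the two spectra coincide. Now apply (2).
\end{proof}

\end{document}
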